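\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\av}[1]{\Big\langle #1\Big\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{Dilute expansion of the permeability of some random beds of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the expansion predicted by Brinkman, Childress, Howells and Hinch for the resistance of a dilute random bed of fixed spheres to a Stokes flow. We obtain the terms of order $\phi^{1/2}$ and $\phi\ln\phi$ in the volume fraction $\phi$, and an explicit formula for the term of order $\phi$. The result covers Poisson spheres and the hard-sphere Gibbs process.
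\end{abstract}

\section{Introduction and presentation of the main result}

The subject of this article is the resistance that a dilute bed of fixed spheres opposes to a slow viscous flow. We define this quantity, recall its behavior for a periodic bed, and then come to random beds, where the answer is different.

Let $\cX$ be a stationary point process in $\RR^3$ with intensity $\rho_1$, and set $\phi=4\pi\rho_1/3$. For $S\subset\RR^3$ we write $B(S)=\bigcup_{x\in S}B_1(x)$. Let $\cH$ be the space of stationary divergence-free vector fields $w$ such that $\E(|w|^2+|\nabla w|^2)<\infty$. Let $\cH_0$ be the subspace of those that vanish on the obstacles $B(\cX)$. We fix a unit vector $e$ and define
\begin{equation}\label{kappa}
\kappa=\inf\big\{\E|\nabla w|^2:\ w\in\cH_0,\ \E w=e\big\}.
\end{equation}
This is the variational form of the cell problem of Darcy's law: $\kappa=e\cdot K^{-1}e$, where $K$ is the permeability (see~\cite{RT,BK}). Conditioning $w$ on $\cX$ shows that $\kappa$ depends only on the law of $\cX$. The ratio $\kappa/\rho_1$ is the mean drag on a sphere, to be compared with the drag $6\pi$ on an isolated sphere.

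For a simple cubic lattice, Hasimoto~\cite{Has} found $\kappa/(6\pi\rho_1)=1+1.7601\,\phi^{1/3}+\cdots$. The leading order was proved for periodic obstacles of general shape by Allaire~\cite{All}. The correction is governed by the distance $\phi^{-1/3}$ between neighbors.

\medskip

In a random bed the relevant length is the much larger screening length $\phi^{-1/2}$. Brinkman~\cite{Bri} described the surroundings of a sphere by a Stokes equation with a friction term, and obtained a correction of order $\phi^{1/2}$. Childress~\cite{Chi}, Howells~\cite{How} and Hinch~\cite{Hin} refined this to
\begin{equation}\label{law}
\frac{\kappa}{6\pi\rho_1}=1+\frac{3}{\sqrt2}\,\phi^{1/2}+\frac{135}{64}\,\phi\ln\phi+\gamma\,\phi+o(\phi),
\end{equation}
see also~\cite{KR}. These derivations are formal. They resum a divergent series, or close an infinite hierarchy of averaged equations.

Rigorous results are less precise. Brinkman's equation has been derived for random obstacles in~\cite{Rub,GH}, and the fluctuations around it are described in~\cite{Rub,HJ} (see~\cite{FOT} for the Laplacian). In these works the size of the domain is comparable to the screening length. For larger domains, Giunti~\cite{Giu} obtains Darcy's law with the leading term of~\eqref{law}. The variational bounds of~\cite{RT} do not capture the term $\phi^{1/2}$. The cluster expansions known for the effective viscosity~\cite{DG} concern freely moving particles, which do not screen the flow. The perturbation series of~\cite{KL,DLP} require a small bounded perturbation of the coefficients. To our knowledge, even the second term of~\eqref{law} had not been proved.

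\medskip

We prove~\eqref{law} by adapting the method that Le Bris, Legoll and Thomines~\cite{LLT} developed for weakly random coefficients. They expand the solution around that of a deterministic problem and write the random part as a sum of responses to single defects. Independence makes these responses orthogonal, the Green function controls their size, and a truncation restores the boundary condition.

Here the defects are not weak, and their Stokes responses are not square integrable. We therefore take Brinkman's operator as the deterministic one, and we iterate the expansion up to third order. The self-consistent choice of the friction is Brinkman's idea, and expanding in screened interactions is the idea of~\cite{Chi,How,Hin}. Representing a sphere by a uniform surface force goes back to~\cite{RP}. What we add is a way to control the error from both sides in infinite volume.

\medskip

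We consider a family of processes $\cX$ indexed by a small parameter $\rho$, and we assume the following, for fixed constants $\ell\ge2$ and $C_0$.
\begin{itemize}
\item[(H1)] $\cX$ is jointly stationary with a Poisson process $\cP$ of intensity $\rho$, whose points are \emph{flagged} independently with probability $\theta\le C_0\rho$. We have $\cX\subset\cP$. Every unflagged point of $\cP$ at distance more than $\ell$ from the rest of $\cP$ belongs to $\cX$.
\item[(H2)] The pair density $\rho_2(y)$ of $\cX$ satisfies $\rho^{-2}\rho_2(y)\to g(|y|)$ almost everywhere as $\rho\to0$.
\end{itemize}
By (H1), $0\le\rho-\rho_1\le C\rho^2$, $\rho_2\le\rho^2$, and $g(r)=1$ for $r>\ell$.

The coefficient $\gamma$ involves the drag on two spheres. Let $\cV$ be the space of divergence-free fields in $L^6(\RR^3)$ with gradient in $L^2(\RR^3)$. For a finite set $S$, let
\begin{equation}\label{R}
R(S)=\min\Big\{\int_{\RR^3}|\nabla w|^2:\ w\in\cV,\ w=e\text{ on }B(S)\Big\},
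\end{equation}
so that $R(\emptyset)=0$ and $R(\{0\})=6\pi$. Let $\lambda(r)$ be the average of $R(\{0,y\})/(12\pi)$ over $|y|=r$. We also set
\[
b(s)=\frac{2}{s^2}\big(1-(1+s)\exp(-s)\big),\qquad a(s)=2\exp(-s)-b(s),\qquad \omega=\frac{a^3+4b^3}{5},
\]
and $c_\omega=\int_0^1(\omega(s)-1)\,\frac{ds}s+\int_1^\infty\omega(s)\,\frac{ds}s$.

\begin{theorem}\label{main}
Under {\rm(H1)} and {\rm(H2)}, the expansion~\eqref{law} holds as $\rho\to0$, with
\[
\gamma=\gamma_{\rm hs}+3\int_0^\infty\big(g(r)-\mathbf 1_{r>2}\big)\big(\lambda(r)-1\big)r^2\,dr,
\]
where
\begin{equation}\label{ghs}
\gamma_{\rm hs}=5+\frac{135}{32}\big(\ln(3\sqrt2)-c_\omega\big)
+3\int_2^\infty\Big(\lambda(r)-1+\frac1r-\frac{9}{8r^2}+\frac{45}{32r^3}\Big)r^2\,dr .
\end{equation}
All these integrals converge absolutely.
\end{theorem}

The first three terms of~\eqref{law} are thus the same for all these processes. The theorem applies to the Poisson process itself, with $g=1$; the spheres may then overlap, and the solid fraction is $1-\exp(-\phi)$. It also applies, with $\theta=0$, $\ell=2$ and $\gamma=\gamma_{\rm hs}$, to every stationary rule that removes overlaps from $\cP$ and keeps the spheres that overlap no other. Examples are the Mat\'ern processes and random sequential addition. The flags are there to include the equilibrium model.

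\begin{theorem}\label{gibbs}
For the Gibbs process of hard spheres of radius one, the expansion~\eqref{law} holds with $\gamma=\gamma_{\rm hs}$ as the activity tends to zero.
\end{theorem}

\begin{remark}
We prove the formula~\eqref{ghs}, but we do not certify a decimal value. The figure usually quoted for hard spheres is $16.456$~\cite{KR}. A rough evaluation of~\eqref{ghs} from the first terms of the two-sphere series of~\cite{JO} gives about $20.3$. We have not traced this difference, and no proof below uses either figure.
\end{remark}

The proof has two parts. In Section~\ref{s2} we build an approximate flow and split the energy into an explicit term and a remainder. Their asymptotics are stated in Section~\ref{s3}. The two theorems are deduced in Section~\ref{s4}, and the postponed proofs are given in Section~\ref{s5}.

\section{Expansion around the Brinkman flow}\label{s2}

Throughout, $\rho$ is small. Constants $C$ depend only on $\ell$ and $C_0$, unless a subscript says otherwise. For a stationary field we write $\|w\|^2=\E|w(0)|^2$. For stationary weights $b_x$ we write $\langle\sum_xb_x\rangle=\E\sum_{x\in[0,1]^3}b_x$. We often use that $\E\sum_xF_x(0)=\langle\sum_x\int F_x\rangle$ for a translation-covariant family of functions $F_x$.

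Let $\sigma$ be the uniform probability measure on the unit sphere, and let $\bar w=\sigma*w$. The Green tensor of the Brinkman system $(-\Delta+\alpha^2)w+\nabla p=F$, $\operatorname{div}w=0$, is
\[
\Gamma_\alpha(x)=\frac{a(\alpha|x|)\,(I-\hat x\otimes\hat x)+2b(\alpha|x|)\,\hat x\otimes\hat x}{8\pi|x|},\qquad \hat x=\frac x{|x|}.
\]
Its trace is $\exp(-\alpha|x|)/(2\pi|x|)$. The measure $\sigma*\sigma$ has radial law $r\,dr/2$ on $[0,2]$. Hence $\sigma*\sigma*\Gamma_\alpha(0)=t^{-1}I$, with
\[
t=\frac{12\pi\alpha}{1-\exp(-2\alpha)}=6\pi\Big(1+\alpha+\frac{\alpha^2}3+O(\alpha^3)\Big).
\]
We choose $\alpha>0$ as the unique solution of $\alpha^2=\rho t$. With $\beta=(6\pi\rho)^{1/2}$, this gives
\begin{equation}\label{alpha}
\alpha^2=6\pi\rho\Big(1+\beta+\frac56\beta^2+O(\beta^3)\Big).
\end{equation}
The response to a single sphere, and its spherical mean, are the even symmetric matrices
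\[
H=t\,\sigma*\Gamma_\alpha,\qquad M=\sigma*H,\qquad\text{so that}\quad M(0)=I.
\]
We denote by $H_0$ and $M_0$ their values for $\alpha=0$, $t=6\pi$. The field $H_0e$ is the classical flow of a translating sphere. Thus $H_0=I$ in $B_1$, and for $r=|x|>1$ the eigenvalues of $H_0$ are $\frac3{2r}-\frac1{2r^3}$ (simple) and $\frac3{4r}+\frac1{4r^3}$ (double).

\begin{lemma}\label{ker}
Let $G(x)=(1+|x|)^{-1}(1+\alpha|x|)^{-2}$. Then $\rho\|G\|_{L^2}^2\le C\alpha$, $\|G\|_{L^4}\le C$, and
\begin{gather}
|H|+|M|+(1+|x|)|\nabla H|\le CG,\label{k1}\\
\|H-H_0\|_{W^{1,\infty}(\RR^3)}\le C\alpha,\qquad \|H-I\|_{W^{1,\infty}(B_1)}\le C\alpha^2,\label{k2}\\
|M-H|+|H-t\Gamma_\alpha|\le C|x|^{-3}\quad\text{for }|x|\ge4.\label{k3}
\end{gather}
The bounds~\eqref{k1} and~\eqref{k3} also hold for $\alpha=0$.
\end{lemma}

\begin{proof}
The bounds on $G$ follow by integration. We have $a(s)=1-\frac43s+O(s^2)$, $b(s)=1-\frac23s+O(s^2)$ and $|a^{(j)}(s)|+|b^{(j)}(s)|\le C(1+s)^{-2-j}$ for $j\le2$. Hence $\Gamma_\alpha-\Gamma_0=O(\alpha)$. Moreover, $\Gamma_\alpha-\Gamma_0+\frac{\alpha}{6\pi}I$ is $O(\alpha^2|x|)$ and its gradient is $O(\alpha^2)$. Since $t=6\pi(1+\alpha+O(\alpha^2))$, this gives~\eqref{k2}, and thus~\eqref{k1} for $|x|\le2$. For larger $|x|$, differentiate the formula for $\Gamma_\alpha$. A second-order Taylor expansion gives~\eqref{k3}, because $\sigma$ has mean zero.
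\end{proof}

We now recall some facts on the Poisson process (see~\cite[Chapters 4, 12 and 18]{LP}). For a functional $F$ of $\cP$ and a finite set $S$, let $F[S]$ be its value at $\cP\cup S$. The Mecke formula states that the expectation of a sum over $m$-tuples of distinct points of $\cP$ is obtained by adding these points to $\cP$ and integrating against $\rho^mdx_1\cdots dx_m$. The Poincar\'e inequality reads $\operatorname{Var}F\le\rho\int\E|F[\{y\}]-F|^2dy$.

Let $I_n(h)$ be the multiple integral of a kernel $h\in L^2(\RR^{3n})$, not necessarily symmetric, against the compensated process. These integrals are centered and orthogonal for different $n\ge1$. We have $\E|I_n(h)|^2\le n!\rho^n\|h\|_{L^2}^2$, with equality for $n=1$. The variable $I_n(h)[S]$ is the sum, over all ways of freezing some of the $n$ variables at distinct points of $S$, of the multiple integral in the remaining variables. Finally, if $h$ has compact support in its first variable, then
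\begin{equation}\label{sko}
I_n(h)=\sum_{x\in\cP}I_{n-1}(h(x,\cdot))\big|_{\cP\setminus\{x\}}-\rho\int I_{n-1}(h(x,\cdot))\,dx .
\end{equation}

Our approximate flow is $v=u+v_3$, where $u=e+v_1+v_2$ and
\[
v_n(z)=(-1)^nI_n\big(H(z-x_1)M(x_1-x_2)\cdots M(x_{n-1}-x_n)\,e\big).
\]
The term $v_1$ is the centered sum of the responses to single spheres. The force on $x\in\cP$ is
\[
q_x=t\,\bar u(x)\big|_{\cP\setminus\{x\}}.
\]
By~\eqref{k1},
\begin{equation}\label{vn}
\|v_n\|^2\le C\alpha^n,\qquad\|\nabla v_n\|^2\le C\rho\,\alp^{\,n-1},\qquad n=1,2,3.
\end{equation}
For a set $T$ of one or two points, we define the deterministic counterparts
\[
q_x^T=6\pi\Big(e-\sum_{x'\in T\setminus\{x\}}M_0(x-x')e\Big),\qquad
v^T=e-\frac1{6\pi}\sum_{x\in T}H_0(\cdot-x)\,q_x^T .
\]

\begin{lemma}\label{palm}
For every finite set $S$, every $x\in S$ and almost every $z$,
\begin{equation}\label{p1}
\E\big(|v[S](z)|^2+|\nabla v[S](z)|^2+|q_x[S]|^2\big)\le C(1+|S|)^6 .
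\end{equation}
If $T$ has one or two points and $x\in T$, then $\E|q_x[T]|^4\le C$ and
\begin{equation}\label{p2}
\E\big(|(v[T]-v^T)(z)|^2+|\nabla(v[T]-v^T)(z)|^2+|q_x[T]-q_x^T|^2\big)\le C\alpha .
\end{equation}
\end{lemma}

\begin{proof}
Freezing variables produces at most $C(1+|S|)^3$ terms. In each of them, every free variable is linked to the preceding point of the chain by a factor bounded by $CG$. The other factors are bounded. A term with $j$ free variables therefore has second moment at most $C\alpha^j$. This proves~\eqref{p1}. By~\eqref{k2}, the terms with $j=0$ add up to $v^T$, or to $q_x^T$, with an error $O(\alpha)$. This proves~\eqref{p2}.

For the fourth moment, recall that $\E I_1(h)^4=3\rho^2\|h\|_{L^2}^4+\rho\|h\|_{L^4}^4$. This handles all the terms of $q_x[T]$ except $\bar v_2(x)$. Let $F$ be a component of $\bar v_2(0)$. Then $F[\{y\}]-F=I_1(h_y)$, with
\[
|h_y(z)|\le C(G(y)+G(z))\,G(y-z)\le CG(y)\,(G(z)+G(y-z)).
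\]
Thus $\E I_1(h_y)^4\le CG(y)^4$. The Poincar\'e inequality for $F^2$ then gives $\E F^4\le C+C(\E F^4)^{1/2}$. We apply this first to truncations of the kernel, for which all moments are finite, and conclude by Fatou's lemma.
\end{proof}

\begin{lemma}\label{eq}
Let $f=\alpha^2(\sigma*\sigma*u-v)$. For every $w\in\cH$,
\begin{equation}\label{weak}
\E[\nabla v:\nabla w]=\alpha^2\,e\cdot\E w-\av{\sum_{x\in\cP}q_x\cdot\bar w(x)}+\E[f\cdot w],
\end{equation}
and
\begin{equation}\label{res}
|\E[f\cdot w]|\le C\rho\,\alpha^{1/2}\,\|\nabla w\|.
\end{equation}
\end{lemma}

\begin{proof}
The pressure associated with $H$ is $t\,x\,\mathbf 1_{|x|>1}/(4\pi|x|^3)$, which is square integrable. Putting it in place of $H$ in $v_1+v_2+v_3$ defines a stationary field $p$ with $\|p\|<\infty$. By~\eqref{sko} and $\rho t=\alpha^2$, we have in the sense of distributions
\[
(-\Delta+\alpha^2)(v-e)+\nabla p=-\sum_{x\in\cP}q_x\,\sigma(\cdot-x)+\alpha^2\sigma*\bar u .
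\]
We test this equation with $\chi w$, where $\chi\in C_c^\infty$ is deterministic and $\int\chi=1$, and take the expectation. The terms containing $\nabla\chi$ vanish by stationarity, and we get~\eqref{weak}.

Write $f=\alpha^2(\sigma*\sigma*u-u)-\alpha^2v_3$. By stationarity and the symmetry of $\sigma*\sigma$,
\[
\E[(\sigma*\sigma*u-u)\cdot w]=-\frac12\int\E\big[(u(z)-u(0))\cdot(w(z)-w(0))\big]\,d(\sigma*\sigma)(z).
\]
This is at most $C\|\nabla u\|\|\nabla w\|\le C\rho^{1/2}\|\nabla w\|$ in absolute value. Next, $v_3=\operatorname{div}\Xi$, where $\Xi$ is defined like $v_3$ with $\nabla\Delta^{-1}H$ in place of $H$. By Plancherel's formula,
\[
\|\nabla\Delta^{-1}H\|_{L^2}^2\le C\int\frac{dk}{|k|^2(|k|^2+\alpha^2)^2}\le C\alpha^{-3}.
\]
Hence $\|\Xi\|^2\le C\rho\,\alpha^{-3}\alpha^2\le C\alpha$, and~\eqref{res} follows.
\end{proof}

Let $w\in\cH_0$ have mean $e$, and set $\psi=w-v$. We apply~\eqref{weak} to $\psi$. Since $\E\psi=0$ and $\bar w(x)=0$ for $x\in\cX$, we obtain the splitting
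\begin{equation}\label{split}
\|\nabla w\|^2=\kappa_0+\cF(\psi)+2\,\E[f\cdot\psi],
\end{equation}
where
\[
\kappa_0=\|\nabla v\|^2+2\av{\sum_{x\in\cP}q_x\cdot\bar v(x)},\qquad
\cF(\psi)=\|\nabla\psi\|^2-2\av{\sum_{x\in\cP\setminus\cX}q_x\cdot(\bar v+\bar\psi)(x)} .
\]

\section{Dilute asymptotics of the two terms}\label{s3}

The term $\kappa_0$ contains all the effects of screening.

\begin{prop}\label{k0}
We have $\kappa_0=\alpha^2\big(1+\rho J_\alpha+O(\alpha^{5/2})\big)$, where
\[
J_\alpha=\int_{\RR^3}\big(|Me|^2-|He|^2-e\cdot M^3e\big).
\]
\end{prop}

The minimum of $\cF$ turns out to be of order $\rho^2$, so only its leading order is needed. It is described by problems with at most two spheres. Let $T$ have one or two points and let $S\subset T$. With $w_S$ the minimizer in~\eqref{R}, we set
\[
\psi^{T,S}=e-w_S-v^T\in\cV,\qquad R_0(T)=\int|\nabla v^T|^2+2\sum_{x\in T}q_x^T\cdot\bar v^T(x).
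\]
Note that $v^T+\psi^{T,S}=0$ on $B(S)$. We abbreviate $R(\{0,y\})$ and $R_0(\{0,y\})$ as $R(y)$ and $R_0(y)$.

\begin{lemma}\label{loc}
We have $\|\nabla\psi^{T,S}\|_{L^2}\le C$. For every $\varphi\in\cV$ that vanishes on $B(S)$,
\begin{equation}\label{EL}
\int\nabla\psi^{T,S}:\nabla\varphi=\sum_{x\in T\setminus S}q_x^T\cdot\bar\varphi(x).
\end{equation}
Moreover,
\begin{equation}\label{en}
\int|\nabla\psi^{T,S}|^2-2\sum_{x\in T\setminus S}q_x^T\cdot(\bar v^T+\bar\psi^{T,S})(x)=R(S)-R_0(T).
\end{equation}
Finally, $R_0(\{0\})=6\pi$ and
\begin{equation}\label{R0}
R_0(y)=12\pi\,e\cdot(I-M_0+M_0^2-M_0^3)(y)\,e,\qquad 0\le R(y)-R_0(y)\le\frac{C}{(1+|y|)^4}.
\end{equation}
\end{lemma}

By~\eqref{R0}, the following integral converges absolutely:
\[
J=\int_{\RR^3}\Big[g(|y|)\Big(\frac{R(y)}{12\pi}-1\Big)-\Big(\frac{R_0(y)}{12\pi}-1\Big)\Big]dy .
\]

The next two statements involve auxiliary lengths $L\ge D>\max(\ell,4)$. We write $o_*(1)$ for a quantity whose absolute value vanishes in the iterated upper limit $\rho\to0$, then $L\to\infty$, then $D\to\infty$.

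\begin{prop}\label{up}
There exists $\Psi\in\cH$ such that $\E\Psi=0$, $v+\Psi\in\cH_0$, $\|\nabla\Psi\|\le C_{D,L}\,\rho$ and
\[
\cF(\Psi)=-6\pi(\rho-\rho_1)+6\pi\rho^2J+\rho^2o_*(1).
\]
\end{prop}

\begin{prop}\label{low}
For this field $\Psi$ and for $\varphi\in\cH_0$, let
\[
\cL(\varphi)=\E[\nabla\Psi:\nabla\varphi]-\av{\sum_{x\in\cP\setminus\cX}q_x\cdot\bar\varphi(x)} .
\]
Then $|\cL(\varphi)|\le\rho\,o_*(1)\,\|\nabla\varphi\|$, uniformly in $\varphi$.
\end{prop}

\section{Proofs of Theorems~\ref{main} and~\ref{gibbs}}\label{s4}

\begin{proof}[Proof of Theorem~\ref{main}]
The competitors in~\eqref{kappa} are the fields $w=v+\Psi+\varphi$ with $\varphi\in\cH_0$ and $\E\varphi=0$. By~\eqref{split},
\[
\|\nabla w\|^2=\kappa_0+\cF(\Psi)+2\,\E[f\cdot\Psi]+\|\nabla\varphi\|^2+2\cL(\varphi)+2\,\E[f\cdot\varphi].
\]
By~\eqref{res}, $\E[f\cdot\Psi]=o(\rho^2)$. The sum of the last three terms vanishes for $\varphi=0$. By~\eqref{res} and Proposition~\ref{low}, it is at least $-\rho^2o_*(1)$ for every $\varphi$. Therefore $\kappa=\kappa_0+\cF(\Psi)+\rho^2o_*(1)$.

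We insert~\eqref{alpha} and Propositions~\ref{k0} and~\ref{up}, noting that $J_\alpha=O(|\ln\alpha|)$ by~\eqref{k1} and~\eqref{k3}. The resulting identity no longer involves $D$ and $L$, and so
\begin{equation}\label{almost}
\frac{\kappa}{6\pi}=\rho_1+\rho\Big(\beta+\frac56\beta^2\Big)+\rho^2(J_\alpha+J)+o(\rho^2).
\end{equation}

It remains to evaluate $J_\alpha+J$. Fix $\Lambda>\max(\ell,4)$. In $B_\Lambda$ we have $H\to H_0$ and $M\to M_0$ uniformly. Outside $B_\Lambda$, both $|Me|^2-|He|^2$ and the integrand of $J$ are $O(|y|^{-4})$. Using~\eqref{R0}, we get
\[
J_\alpha+J=\int_{B_\Lambda}\Big[g\Big(\frac R{12\pi}-1\Big)+e\cdot M_0e-|H_0e|^2\Big]-\int_{\RR^3\setminus B_\Lambda}e\cdot M^3e+O(\Lambda^{-1})+o(1).
\]
For each matrix field $A$ appearing here, the spherical average of $e\cdot Ae$ is $\frac13\operatorname{tr}A$. We have $\frac13\operatorname{tr}M_0=\sigma*\sigma*|\cdot|^{-1}$. For $r=|y|>1$, we have $\frac13\operatorname{tr}H_0^2=\frac9{8r^2}-\frac1{4r^4}+\frac1{8r^6}$. Hence
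\[
\frac1{4\pi}\int_{B_\Lambda}e\cdot M_0e=\frac{\Lambda^2}2-\frac13,\qquad
\frac1{4\pi}\int_{B_\Lambda}|H_0e|^2=\frac{9\Lambda}8-1+O(\Lambda^{-1}).
\]
Also, $\frac13\operatorname{tr}(6\pi\Gamma_\alpha)^3=\frac{45}{32}\,\omega(\alpha r)\,r^{-3}$. With~\eqref{k3}, this gives
\[
\frac1{4\pi}\int_{\RR^3\setminus B_\Lambda}e\cdot M^3e=\frac{45}{32}\big(c_\omega-\ln(\alpha\Lambda)\big)+O(\Lambda^{-1})+o(1).
\]
The same traces and~\eqref{R0} show that $\lambda(r)=1-\frac1r+\frac9{8r^2}-\frac{45}{32r^3}+O(r^{-4})$. The integral in~\eqref{ghs} therefore converges; call it $I_{\rm hs}$. Letting $\rho\to0$ and then $\Lambda\to\infty$, we obtain
\[
\frac{J_\alpha+J}{4\pi}=\int_0^\infty(g-\mathbf 1_{r>2})(\lambda-1)r^2dr+I_{\rm hs}+\frac5{12}+\frac{45}{32}\big(\ln(2\alpha)-c_\omega\big)+o(1).
\]
Finally, $4\pi\rho=3\phi+O(\phi^2)$, $\beta=\frac3{\sqrt2}\phi^{1/2}+O(\phi^{3/2})$ and $\ln(2\alpha)=\frac12\ln\phi+\ln(3\sqrt2)+o(1)$. We divide~\eqref{almost} by $\rho_1$. The term $\frac56\beta^2$ contributes $\frac{15}4\phi$, and $\frac{15}4+3\cdot\frac5{12}=5$. This yields~\eqref{law} with the stated $\gamma$.
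\end{proof}

\begin{proof}[Proof of Theorem~\ref{gibbs}]
Let $\rho$ be the activity. We use the following construction from~\cite{FFG}. Points are born in $\RR^3$ at rate $\rho$ per unit volume and time, and have independent exponential lifetimes of mean one. An \emph{ancestor} of a point is a point at distance less than $2$ that is alive at its birth. If $\rho|B_2|<1$, all families of successive ancestors are almost surely finite. One can then keep a point exactly when none of its ancestors is kept. The kept points alive at time $0$ form the Gibbs process $\cX$, and all the points alive at time $0$ form a Poisson process $\cP$ of intensity $\rho$.

Take $\ell=4$. Consider the points of $\cP$ at distance more than $4$ from the rest of $\cP$, and flag those that have an ancestor. Such ancestors are dead at time $0$, and they lie in disjoint balls for different points. Conditionally on $\cP$, these flags are thus independent, with a common probability $\theta\le\rho|B_2|$. We flag the other points of $\cP$ with new independent coins of the same probability. Then (H1) holds.

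By the Gibbs property, $\rho^{-2}\rho_2(y)$ equals $\mathbf 1_{|y|>2}$ times the probability that $\cX$ avoids $B_2(0)\cup B_2(y)$. Hence (H2) holds with $g=\mathbf 1_{r>2}$, and Theorem~\ref{main} applies.
\end{proof}

\section{Proofs of the dilute asymptotics}\label{s5}

We first record three standard divergence-free truncations.

\begin{lemma}\label{cut}
There are linear maps $\mathcal E$, $\cC_L$ and $\mathcal T_Z$, acting on divergence-free $H^1$ fields $w$ and producing divergence-free fields in $H^1(\RR^3)$, with the following properties.
\begin{itemize}
\item[(i)] For $w$ defined in $B_1$, the field $\mathcal Ew$ equals $w$ in $B_1$ and vanishes outside $B_2$. Moreover, $\|\nabla\mathcal Ew\|_{L^2}\le C\|w\|_{H^1(B_1)}$.
\item[(ii)] For $w$ defined in $B_{2L}$, the field $\cC_Lw$ equals $w$ in $B_L$ and vanishes outside $B_{2L}$. On $A=B_{2L}\setminus B_L$, we have $\|\nabla\cC_Lw\|_{L^2(A)}\le C(\|\nabla w\|_{L^2(A)}+\|w\|_{L^6(A)})$.
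\item[(iii)] For $r\ge4$, a finite set $Z\subset B_{r-2}$ and $w$ defined in $B_r$, the field $\mathcal T_Zw$ equals $w$ in $B(Z)$ and vanishes at distance more than $2$ from $Z$. Moreover, $\|\nabla\mathcal T_Zw\|_{L^2}\le Cr\|w\|_{H^1(B_r)}$.
\end{itemize}
\end{lemma}

\begin{proof}
On the unit ball, $w=\operatorname{curl}\Phi$, where $\Phi$ depends linearly on $w$ and $\|\Phi\|_{H^2}\le C\|w\|_{H^1}$ (see~\cite{CM}). For (i), extend $\Phi$ to an element of $H_0^2(B_2)$ and take the curl. For (iii), scaling gives a potential on $B_r$ with $\|\Phi\|_{H^2(B_r)}\le Cr\|w\|_{H^1(B_r)}$. Take $\operatorname{curl}(\chi\Phi)$, where $\chi$ is a fixed mollification of the indicator of the $3/2$-neighborhood of $Z$. For (ii), multiply $w$ by a radial cutoff and correct the divergence with Bogovskii's operator on $A$ (see~\cite[Chapter III]{Gal}). The estimate is scale invariant.
\end{proof}

\subsection{The explicit term}

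\begin{proof}[Proof of Proposition~\ref{k0}]
Taking $w=v$ in~\eqref{weak} and using the Mecke formula, we find
\begin{equation}\label{k0a}
\kappa_0=\alpha^2+\E[f\cdot v]+\alpha^2\,\E\big[\bar u(0)\cdot\bar v^+(0)\big],\qquad\text{where }v^+=v[\{0\}].
\end{equation}
By orthogonality,
\[
\alpha^{-2}\,\E[f\cdot v]=\sum_{n=1}^2\big(\|\bar v_n\|^2-\|v_n\|^2\big)-\|v_3\|^2=\rho\int\big(|Me|^2-|He|^2\big)+O(\alpha^3).
\]
Here we used~\eqref{vn} and the bound $\big|\|\bar v_2\|^2-\|v_2\|^2\big|\le C\|\nabla v_2\|^2$, which is obtained as in the proof of~\eqref{res}.

Freezing one variable at $0$ gives
\begin{equation}\label{vplus}
v^+(z)=v(z)-H(z)\bar u(0)+I_1\big(H(z-y)M(y)e\big)+\Theta(z),
\end{equation}
where
\[
\Theta(z)=-I_2\Big(H(z-y_1)\big[M(y_1)+M(y_1-y_2)\big]M(y_2)\,e\Big).
\]
By~\eqref{k1} and Young's inequality,
\begin{equation}\label{theta}
\E\|\Theta\|_{H^1(B_1)}^2\le C\rho^2\,\|G\|_{L^4}^4\|G\|_{L^2}^2\le C\rho\,\alpha .
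\end{equation}
Since $M(0)=I$, we deduce from~\eqref{vplus} that $\bar v^+(0)=I_1(M^2e)+\bar\Theta(0)+\bar v_3(0)$. By orthogonality again,
\[
\E\big[\bar u(0)\cdot\bar v^+(0)\big]=-\rho\int e\cdot M^3e+\E\big[\bar v_2(0)\cdot\bar\Theta(0)\big].
\]
The last term is $O(\alpha^{5/2})$ by~\eqref{vn} and~\eqref{theta}. We conclude with~\eqref{k0a}.
\end{proof}

\subsection{Restoring the no-slip condition}

\begin{proof}[Proof of Lemma~\ref{loc}]
Truncating the constant field $e$ shows that $R(S)\le C$, whence the first bound. For every $\varphi\in\cV$,
\begin{equation}\label{vT}
\int\nabla v^T:\nabla\varphi=-\sum_{x\in T}q_x^T\cdot\bar\varphi(x).
\end{equation}
Together with the Euler--Lagrange equation for $w_S$, this gives~\eqref{EL}. Expanding $R(S)=\int|\nabla v^T+\nabla\psi^{T,S}|^2$ with~\eqref{vT} gives~\eqref{en}.

Taking $\varphi=v^T-e$ in~\eqref{vT}, we get $R_0(T)=\sum_{x\in T}q_x^T\cdot(e+\bar v^T(x))$. For a single point, $\bar v^T(x)=0$. For $T=\{0,y\}$, we have $\bar v^T(x)=M_0(y)^2e$ at both points. The formulas for $R_0$ follow.

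By~\eqref{en}, $R(y)-R_0(y)$ is the energy of $\psi^{T,T}$. By~\eqref{EL}, this is the least energy of a field of $\cV$ equal to $-v^T$ on $B(T)$. On $B_1$ we have
\[
v^T(z)=\big(M_0(y)-H_0(z-y)+H_0(z-y)M_0(y)\big)e,
\]
which is $O(|y|^{-2})$ in $H^1(B_1)$. The same holds on $B_1(y)$. For $|y|>4$, applying $\mathcal E$ on each ball proves the last bound. For $|y|\le4$ it follows from $\|\nabla\psi^{T,T}\|_{L^2}\le C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{up}]
We sort the points of $\cP$ into three classes.
\begin{itemize}
\item A point is \emph{regular} if it is unflagged and has no other point within distance $D$. Regular points belong to $\cX$.
\item A \emph{defect} is a set $T$ consisting of one flagged point, or of two points at distance at most $D$, with no other point within distance $5L$ of $T$. We denote its center by $x_T$, and we write $S=T\cap\cX$.
\item The remaining points are \emph{exceptional}.
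\end{itemize}
An exceptional point has two other points within distance $6L$, or else it is flagged and has one. By the Mecke formula and~\eqref{p1},
\begin{equation}\label{exc}
\av{\sum_{x\text{ exceptional}}\big(1+|q_x|^2+\|v\|_{H^1(B_8(x))}^2\big)}\le C_L\,\rho^3 .
\end{equation}
We group the exceptional points into \emph{clusters} $Z$ by linking those at distance at most $4$. Let $x_Z$ be the first point of $Z$ in lexicographic order.

\medskip\noindent\textbf{Step 1: Definition of $\Psi$.}
With the operators of Lemma~\ref{cut} centered at $x$, $x_T$ and $x_Z$ respectively, and with $r=4|Z|$ in (iii), we set
\[
\psi_x=-\mathcal Ev\quad(x\text{ regular}),\qquad\psi_T=\cC_L\big(\psi^{T,S}+v^T-v\big),\qquad\psi_Z=-\mathcal T_Zv .
\]
Let $\Psi$ be the sum of all these fields. Their supports are essentially disjoint, and each of them vanishes on the balls around the points that are not its own. Hence $v+\Psi$ vanishes on $B(\cX)$, and also on the balls around all exceptional points.

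The estimates below, with Poincar\'e's inequality for each piece, show that $\Psi\in\cH$. Each piece is divergence-free with compact support, so it has zero integral. Thus $\E\Psi=0$.

\medskip\noindent\textbf{Step 2: Regular points.}
On $B_1$, we rewrite~\eqref{vplus} as
\[
v^+=I_1(h)+\big(v_2-\bar v_2(0)\big)+(I-H)\bar u(0)+v_3+\Theta,
\]
where $h(z,y)=\big(M(y)-H(z-y)+H(z-y)M(y)\big)e$. By~\eqref{k2}, \eqref{vn} and~\eqref{theta}, the last four terms have mean square at most $C\rho\alpha$ in $H^1(B_1)$. By~\eqref{k1}, $\|h(\cdot,y)\|_{H^1(B_1)}\le C(1+|y|)^{-2}$. If $\cP$ has no point in $B_D$, then
\[
I_1(h)=I_1(h\mathbf 1_{|y|>D})-\rho\int_{B_D}h\,dy .
\]
The Mecke formula therefore gives
\begin{equation}\label{reg}
\av{\sum_{x\text{ regular}}\|\nabla\psi_x\|_{L^2}^2}\le C\rho\Big(\frac\rho D+\rho^2D^2+\rho\alpha\Big)=\rho^2o_*(1).
\end{equation}

\medskip\noindent\textbf{Step 3: Exceptional points.}
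A cluster with $m$ points satisfies $\|\nabla\psi_Z\|_{L^2}^2\le Cm^2\|v\|^2_{H^1(B_{4m}(x_Z))}$. By~\eqref{exc}, the clusters with $m\le2$ contribute at most $C_L\rho^3$.

For $m\ge3$, we sum over all the connected $m$-point subsets of $\cP$. By Cayley's formula, their Mecke measure per unit volume is at most $\rho^mm^{m-2}|B_4|^{m-1}/m!\le(C\rho)^m$. By~\eqref{p1}, they contribute at most $Cm^{11}(C\rho)^m$. In particular all clusters are finite, and
\begin{equation}\label{clu}
\av{\sum_Z\|\nabla\psi_Z\|_{L^2}^2}\le C_L\,\rho^3 .
\end{equation}

\medskip\noindent\textbf{Step 4: Defects.}
Define
\begin{gather*}
\tau_T=\max_{S'\subset T}\Big(\|\nabla\psi^{T,S'}\|_{L^2(\RR^3\setminus B_L(x_T))}+\|\psi^{T,S'}\|_{L^6(\RR^3\setminus B_L(x_T))}\Big),\\
\delta_T=\tau_T+\|\nabla\cC_L(v-v^T)\|_{L^2}+\sum_{x\in T}|q_x-q_x^T| .
\end{gather*}
The number $\tau_T$ is bounded, and for each fixed $T$ it tends to zero as $L\to\infty$. For nonnegative translation-invariant $F$, the Mecke formula gives
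\[
\av{\sum_TF(T)}\le\rho\theta\,\E F(\{0\})+\frac{\rho^2}2\int_{B_D}\E F(\{0,y\})\,dy,
\]
where the points of $T$ are added to $\cP$ on the right. By~\eqref{p2} and dominated convergence,
\begin{equation}\label{del}
\av{\sum_T(\delta_T+\delta_T^2)}=\rho^2o_*(1).
\end{equation}

We have $\|\nabla(\psi_T-\psi^{T,S})\|_{L^2}\le C\delta_T$, and $v+\psi_T=v^T+\psi^{T,S}$ in $B_L(x_T)$. By~\eqref{en}, the contribution of $T$ to $\cF(\Psi)$ is thus $R(S)-R_0(T)+O(\delta_T+\delta_T^2)$. The exceptional points do not contribute to the linear part of $\cF(\Psi)$, since $v+\Psi$ vanishes on their balls. With~\eqref{reg}, \eqref{clu} and~\eqref{del}, we obtain $\|\nabla\Psi\|\le C_{D,L}\,\rho$ and
\[
\cF(\Psi)=\av{\sum_T\big(R(S)-R_0(T)\big)}+\rho^2o_*(1).
\]

\medskip\noindent\textbf{Step 5: Conclusion.}
We write
\[
R(S)-R_0(T)=-6\pi|T\setminus S|+\big(R(S)-6\pi|S|\big)-\big(R_0(T)-6\pi|T|\big).
\]
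The second term vanishes unless $|S|=2$, and the third vanishes unless $|T|=2$. The removed points that lie in no defect have density at most $C_L\rho^3$. So do the pairs at distance at most $D$ that are not defects. Hence the above average equals
\[
-6\pi(\rho-\rho_1)+\frac12\int_{B_D}\Big[\rho_2(y)\big(R(y)-12\pi\big)-\rho^2\big(R_0(y)-12\pi\big)\Big]dy+O_L(\rho^3).
\]
The proposition follows from (H2), the bound $\rho_2\le\rho^2$ and the convergence of $J$.
\end{proof}

\subsection{Near-optimality of the corrected field}

Call a point \emph{irregular} if it is not regular. We use that a cube whose side is the screening length contains many regular points, but typically no irregular one. For $\varphi\in\cH_0$, let
\[
N_x(\varphi)=\|\nabla\varphi\|_{L^2(B_{5L}(x))}+\|\varphi\|_{L^6(B_{5L}(x))}.
\]

\begin{lemma}\label{scr}
Fix $D$ and $L$, and let $\rho$ be small enough. For all stationary weights $b_x\ge0$ carried by the irregular points, and all $\varphi\in\cH_0$,
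\[
\av{\sum_xb_xN_x(\varphi)}\le C\Big(\av{\sum_xb_x^2}+o(\rho)\av{\sum_xb_x^4}^{1/2}\Big)^{1/2}\|\nabla\varphi\| .
\]
The constant $C$ is absolute, and $o(\rho)$ depends only on $D$ and $C_0$.
\end{lemma}

\begin{proof}
\textbf{Step 1: A Sobolev inequality.}
Let $s=\rho^{-1/3}$, and tile $Q_k(x)=x+(-ks,ks)^3$ by $8k^3$ cubes of side $s$. Call a tile \emph{occupied} if it contains exactly one point of $\cP$, and this point is unflagged and lies in the concentric cube of side $s/2$. Such a point is regular, so $\varphi$ vanishes on a unit ball in the tile. Tiles are occupied independently, with probability $(1-\theta)\exp(-1)/8>1/25$.

Let $k_x$ be the least integer $k\ge k_0:=\lceil\rho^{-1/6}\rceil$ such that at least one percent of the tiles of $Q_k(x)$ are occupied. For fixed $x$ and $k\ge k_0$, the probability that $k_x>k$ is at most $C\exp(-k^3/C)$. This remains true if two points are added to $\cP$.

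On any cube $Q$, the Sobolev--Poincar\'e inequality reads $\|\varphi-\varphi_Q\|_{L^6(Q)}\le C\|\nabla\varphi\|_{L^2(Q)}$, where $\varphi_Q$ is the mean of $\varphi$ on $Q$. On an occupied tile $Q'$ it implies $|\varphi_{Q'}|\le C\|\nabla\varphi\|_{L^2(Q')}$, and therefore
\[
\|\varphi\|_{L^2(Q')}^2\le Cs^3\|\nabla\varphi\|_{L^2(Q')}^2 .
\]
Now let $Q=Q_{k_x}(x)$, and let $A$ be the union of its occupied tiles. Since $s\le k_x^2$, we have $\|\varphi\|_{L^2(A)}\le Ck_xs\|\nabla\varphi\|_{L^2(Q)}$. By Poincar\'e's inequality, $|\varphi_Q||A|^{1/2}$ obeys the same bound. As $|A|\ge|Q|/100$, it follows that $\|\varphi\|_{L^6(Q)}\le C\|\nabla\varphi\|_{L^2(Q)}$. For small $\rho$ the cube $Q$ contains $B_{5L}(x)$, so that
\[
N_x(\varphi)\le C\|\nabla\varphi\|_{L^2(Q_{k_x}(x))}.
\]

\medskip\noindent\textbf{Step 2: Overlap of the cubes.}
Let $n_x$ be the number of irregular points in $Q_{2k_x}(x)$. Given $z$, list the irregular points $x$ such that $z\in Q_{k_x}(x)$ in order of increasing $|x-z|_\infty$. The $j$-th one has $n_x\ge j$. Hence $\sum_xn_x^{-2}\mathbf 1_{z\in Q_{k_x}(x)}\le\pi^2/6$. By Step 1 and the Cauchy--Schwarz inequality,
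\[
\av{\sum_xb_xN_x(\varphi)}\le C\av{\sum_xb_x^2n_x^2}^{1/2}\|\nabla\varphi\| .
\]
Since $n_x^2\le8+2(n_x-2)_+^2$, it is now enough to show that
\begin{equation}\label{nx}
\av{\sum_{x\text{ irregular}}(n_x-2)_+^4}=o(\rho^2).
\end{equation}

An irregular point is flagged or has a neighbor within distance $D$. By the Mecke formula, \eqref{nx} will follow if $\E(n_x[T]-2)_+^4\to0$, uniformly over the sets $T\ni x$ of at most two points. Let $Y_k$ be the number of irregular points of $\cP$ in $Q_{2k}(x)$ before $T$ is added. Then $(n_x[T]-2)_+$ is at most $Y_{k_x}$ plus the number of points of $\cP$ within distance $D$ of $T$. This last number has fourth moment $O_D(\rho)$.

The variable $Y_{k_0}$ is bounded by a sum of $O(\rho^{-3/2})$ counts of irregular points in unit cubes. These counts have a range of dependence $O(D)$, and their first four moments are $O_D(\rho^2)$. Splitting them into independent classes and applying Rosenthal's inequality, we get $\E Y_{k_0}^4\le C_D\rho^{1/2}$.

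For $k>k_0$, we bound $Y_k$ by the number of all points of $\cP$ in $Q_{2k}(x)$. This gives $\E[Y_k^4\mathbf 1_{k_x=k}]\le Ck^{12}\exp(-k^3/C)$. The sum over $k>k_0$ tends to zero, which proves~\eqref{nx}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{low}]
By~\eqref{reg}, \eqref{clu} and~\eqref{del},
\[
\Big\|\nabla\Psi-\sum_T\nabla\cC_L\psi^{T,S}\Big\|=\rho\,o_*(1).
\]
We may therefore replace $\Psi$ by $\sum_T\cC_L\psi^{T,S}$ in $\cL$.

For a defect $T$, let $\varphi_T=\cC_{2L}\varphi$, with center $x_T$. This field belongs to $\cV$, equals $\varphi$ on $B_{2L}(x_T)$ and vanishes on $B(S)$. For $x\in T$, it satisfies $\|\nabla\varphi_T\|_{L^2}\le CN_x(\varphi)$. By~\eqref{EL},
\[
\int\nabla\cC_L\psi^{T,S}:\nabla\varphi=\int\nabla\cC_L\psi^{T,S}:\nabla\varphi_T
=\sum_{x'\in T\setminus S}q_{x'}^T\cdot\bar\varphi(x')+O\big(\tau_TN_x(\varphi)\big).
\]
The trace inequality gives $|\bar\varphi(x)|\le CN_x(\varphi)$ for every $x$. Every point of $\cP\setminus\cX$ is irregular. Consequently,
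\[
|\cL(\varphi)|\le\rho\,o_*(1)\|\nabla\varphi\|+C\av{\sum_{x\text{ irregular}}b_xN_x(\varphi)},
\]
where $b_x=\tau_T+|q_x-q_x^T|$ if $x$ lies in a defect $T$, and $b_x=|q_x|$ if $x$ is exceptional.

By~\eqref{exc} and~\eqref{del}, $\langle\sum_xb_x^2\rangle=\rho^2o_*(1)$. Moreover $b_x\le C+|q_x|$, so the Mecke formula and the fourth moment bound of Lemma~\ref{palm} give $\langle\sum_xb_x^4\rangle\le C_D\rho^2$. Lemma~\ref{scr} now yields the claim.
\end{proof}

\end{document}
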